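\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title[Ising models and singular frequencies]{Layered Ising models, singular frequencies and discontinuous phase transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the nearest-neighbour ferromagnetic Ising model on $\Z^2$ with couplings that vary quasi-periodically from column to column. We prove that its spontaneous magnetization can jump at the critical temperature, even for an arbitrarily weak real-analytic modulation.

Whether this can happen is decided by the uniform Diophantine properties of the frequency vector. Smooth examples exist if and only if its uniform exponent is infinite. For analytic examples we find the threshold up to a logarithmic factor in the exponent.

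Two frequencies suffice. With one frequency and couplings of bounded variation the transition is always continuous.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{A short account of continuity at the critical point}

The phase transition of a ferromagnet is called continuous if the spontaneous magnetization vanishes at the critical temperature. For the nearest-neighbour Ising model this is known

\begin{itemize}
\item on $\Z^2$, from the formula of Onsager and Yang \cite{Ya};
\item on $\Z^d$, $d\ge 3$, by Aizenman, Duminil-Copin and Sidoravicius \cite{ADS};
\item on biperiodic planar graphs, by Duminil-Copin and Lis \cite{DL}.
\end{itemize}

Order at the critical point is known to occur with long-range interactions \cite{ACCN}, and on several half-planes glued along a line \cite{DGT}.

Much less is known when the couplings are stationary but not periodic. The classical testing ground is the layered model of McCoy and Wu \cite{MW}, whose couplings are constant in one direction. According to Luck \cite{Lu}, its behaviour is governed by the fluctuations of the partial sums of the couplings. Bounded fluctuations should preserve the behaviour of the homogeneous model, and unbounded ones should smooth the singularity of the free energy. Iglói and Turban \cite{IT} found a jump of the \emph{surface} magnetization for the Rudin--Shapiro sequence. In the bulk, the transitions described for independent layers \cite{Fi} and for strongly modulated quasi-periodic chains \cite{CCL} have new exponents, but remain continuous.

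On the rigorous side, Gallone and Mastropietro \cite{GM} proved that a weak analytic modulation, with one Diophantine frequency in each lattice direction, preserves the exponents of the energy correlations. They expect a different behaviour without their assumptions. Chelkak, Hongler and Mahfouf \cite{CHM} expressed the magnetization of a layered half-plane as a determinant, and asked when it vanishes far from the boundary.

\subsection{Outline of the results}

We address the following question: is the transition of the planar Ising model continuous for all quasi-periodic couplings, as it is for periodic ones? As far as we know this was open, even for weak analytic modulations. The answer is no.

We take the couplings in the $j$-th column to be functions of $x+j\alpha\in\T^d$, and we put
\[
\psi_\alpha(H)=\min\{\|k\cdot\alpha\|:\ k\in\Z^d,\ 0<|k|\le H\}.
\]
Here $\|\cdot\|$ is the distance to $\Z$ and $|\cdot|$ is the supremum norm. We prove the following.

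\begin{itemize}
\item Suppose that $\psi_\alpha(H)\le \exp(-H\log^6H)$ for all large $H$. Such vectors exist for every $d\ge2$. Then every analytic layered model, including the homogeneous one, has arbitrarily small analytic perturbations which are magnetized at the critical point for almost every $x$. For other analytic couplings, the mean magnetization jumps from $0$ to a value arbitrarily close to $1$ (Theorem~\ref{thm:analytic}).

\item Conversely, a jump with analytic couplings forces $\psi_\alpha(H)\le e^{-cH}$ for some $c>0$ and all large $H$ (Theorem~\ref{thm:cont}).

\item A jump is possible with $C^\infty$ couplings if and only if $\psi_\alpha$ decays faster than every power. With H\"older couplings it is possible for every $\alpha$ (Theorem~\ref{thm:smooth}).

\item If $d=1$ and the couplings have bounded variation, the transition is continuous for every irrational $\alpha$ and every $x$ (Theorem~\ref{thm:one}).
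\end{itemize}

Thus it is not enough that $\alpha$ be Liouville. It must be very well approximable at \emph{every} scale, that is, strongly singular in the sense of Khintchine \cite{Kh}. All our frequencies act along the same lattice direction, so the examples lie outside the class considered in \cite{GM}.

The examples superpose infinitely many periodic patterns. Each pattern slightly favours order on most of its period and compensates inside a thin wall. Almost every site is close to only finitely many walls. Fisher's decimation picture \cite{Fi} suggests that such a site stays magnetized if the bias of each pattern, summed over one period of the previous pattern, is large. For analytic couplings this requires resonances whose time scales overlap. The idea of producing such an overlap with two frequencies is due to Yoccoz \cite{Yo}, who used it to show that the Denjoy--Koksma inequality fails on $\T^2$; see also Fayad \cite{Fa}.

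The proofs do not use decimation. We write the magnetization as a minor of an orthogonal matrix and estimate the entries of that matrix through currents in an electrical network.

\section{Background}

\subsection{Layered models}

Let $(K_j)_{j\in\Z}$ and $(L_j)_{j\in\Z}$ be sequences in a compact subinterval of $(0,\infty)$. The associated layered model gives $\sigma\in\{\pm1\}^{\Z^2}$ the formal weight
\[
\exp\sum_{j,y\in\Z}\big(K_j\,\sigma_{j,y}\sigma_{j+1,y}+L_j\,\sigma_{j+1,y}\sigma_{j+1,y+1}\big).
\]
Let $m$ be the expectation of $\sigma_{0,0}$ in the plus state. Let $\langle\cdot\rangle_N$ be the state in the vertical strip whose columns $\pm N$ are fixed to $+1$, and put $m_N=\langle\sigma_{0,0}\rangle_N$. By the Griffiths inequalities, expectations of products of spins are nondecreasing in the couplings, and $m_N\downarrow m$ (see \cite[Chapter 3]{FV}).

We define the \emph{potential} $F\colon\Z\to\R$ by
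\begin{equation}\label{eq:F}
F_0=0,\qquad F_{j+1}-F_j=2L_j+\log\tanh K_j .
\end{equation}
For constant couplings, $F$ is increasing exactly in the ordered phase.

\subsection{A determinant for the magnetization}

Let $\Lambda=\{-N,\dots,N-1\}$. For $j\in\Lambda$ we write
\[
c_j=\cosh K_j,\quad s_j=\sinh K_j,\quad t_j=\tanh K_j,\quad
u_j=\frac{e^{F_j}}{c_j},\quad v_j=\frac{e^{-F_j}}{s_j}.
\]
We put $\tau_j=e^{-2L_j}$ for $j\le N-2$, so that $e^{F_{j+1}-F_j}=t_j/\tau_j$, and we put $\tau_{N-1}=0$. Let $B$ be the upper triangular matrix indexed by $\Lambda$ with
\[
B_{jl}=u_jv_l\quad (j<l),\qquad B_{jj}=c_j^2u_jv_j=1/t_j .
\]
Let $G=(BB^T)^{-1/2}B$ be its orthogonal polar factor.

\begin{lemma}\label{lem:det}
For every $S\subset\Lambda$ we have $\big\langle\prod_{j\in S}\sigma_{j,0}\sigma_{j+1,0}\big\rangle_N=\det (G_{jl})_{j,l\in S}$.
\end{lemma}

This is a form of the free fermion solution of Schultz, Mattis and Lieb \cite{SML}. A similar formula for the zig-zag half-plane is \cite[Theorem 1.1]{CHM}. We derive the version above in the appendix.

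Let $\Gamma=(G_{jl})_{j<0\le l}$. We apply the lemma with $S=\{j<0\}$. Since $\sigma_{-N,0}=1$ and $G$ is orthogonal,
\begin{equation}\label{eq:det}
m_N^2=\det(1-\Gamma\Gamma^T),\qquad\text{hence}\qquad
1-\|\Gamma\|_{\HS}^2\le m_N^2\le e^{-\|\Gamma\|_{\HS}^2}.
\end{equation}
Here $\|\cdot\|_{\HS}$ is the Hilbert--Schmidt norm. With $S=\{0\}$, the Griffiths inequalities give
\begin{equation}\label{eq:G00}
G_{00}\ge t_0 .
\end{equation}

\subsection{Uniform approximation}

We always assume that $1,\alpha_1,\dots,\alpha_d$ are rationally independent.

\begin{definition}
The \emph{uniform exponent} of $\alpha$ is
\[
\hat\omega(\alpha)=\liminf_{H\to\infty}\frac{-\log\psi_\alpha(H)}{\log H}.
\]
\end{definition}

Dirichlet's theorem gives $\hat\omega(\alpha)\ge d$. Equality holds for almost every $\alpha$, and for every $\alpha$ when $d=1$. We refer to \cite{Ca} for these facts and for continued fractions.

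We write $S_q\varphi(x)=\sum_{i=0}^{q-1}\varphi(x+i\alpha)$. Suppose that $d=1$ and that $\varphi$ has zero mean and bounded variation. The Denjoy--Koksma inequality \cite{He} states that
\begin{equation}\label{eq:DK}
\sup_x|S_q\varphi(x)|\le\operatorname{Var}\varphi
\end{equation}
for every denominator $q$ of a convergent of $\alpha$.

\section{The class of quasi-periodic models}

\subsection{Definition}

Let $J_h,J_v\colon\T^d\to(0,\infty)$ be Riemann integrable and bounded away from zero. At inverse temperature $\beta>0$ and phase $x\in\T^d$ we take
\[
K_j=\beta J_h(x+j\alpha),\qquad L_j=\beta J_v(x+j\alpha),
\]
and we denote the magnetization at the origin by $m(\beta,x)$. The magnetization in column $j$ is then $m(\beta,x+j\alpha)$. The increments of the potential are the Birkhoff sums of
\[
\varphi_\beta=2\beta J_v+\log\tanh(\beta J_h).
\]
The mean of $\varphi_\beta$ is continuous in $\beta$ and increases strictly from $-\infty$ to $+\infty$. We define $\beta_c$ by $\int\varphi_{\beta_c}\,dx=0$, which is the criticality condition of \cite{MW}.

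\subsection{Two criteria and the critical temperature}

The next two propositions hold for any layered model. They are proved in Section~\ref{sec:currents}. For $j<l$ we define the \emph{rise}
\[
R(j,l)=\max_{j\le i\le l}\ \max(F_i-F_j,\ F_l-F_i).
\]
It vanishes exactly when $F$, restricted to $[j,l]$, is maximal at $j$ and minimal at $l$.

\begin{proposition}\label{prop:pos}
If $\sum_{j<0\le l}e^{-2R(j,l)}<\infty$, then $m>0$.
\end{proposition}

\begin{proposition}\label{prop:zero}
If $\liminf_{q\to\infty}\sup_j|F_{j+q}-F_j|<\infty$, then $m=0$.
\end{proposition}

We first use them to check that $\beta_c$ is the threshold for magnetization.

\begin{proposition}\label{prop:crit}
For every $x$, we have $m(\beta,x)=0$ if $\beta<\beta_c$, and $m(\beta,x)>0$ if $\beta>\beta_c$.
\end{proposition}

\begin{proof}
The Birkhoff averages of the Riemann integrable function $\varphi_\beta$ converge uniformly. If $\beta>\beta_c$, then $R(j,l)\ge F_l-F_j\ge c(l-j)-C$ for some $c,C>0$, and Proposition~\ref{prop:pos} applies.

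If $\beta<\beta_c$, choose $q$ such that $F_{j+q}<F_j$ for all $j$. For $kq\le j<(k+1)q$, increase $L_j$ by $(F_{kq}-F_{(k+1)q})/2q$. The new couplings are bounded, and so is the new potential. By Proposition~\ref{prop:zero} the new magnetization is zero. By monotonicity so is the old one.
\end{proof}

The function $m(\cdot,x)$ is a decreasing limit of continuous nondecreasing functions, so it is right-continuous. It is therefore continuous at $\beta_c$ if and only if $m(\beta_c,x)=0$.

\begin{definition}
The model has a \emph{discontinuous transition} if $m(\beta_c,x)>0$ for almost every $x$.
\end{definition}

\section{Magnetization, currents and the potential}\label{sec:currents}

Unless stated otherwise, constants in this section depend only on the compact interval containing the couplings.

\subsection{An electrical network}

For $k\in\Lambda$ put
\[
\mu_k=u_k^2,\qquad r_k=(1-\tau_k^2)\,t_k^{-2}e^{-2F_k}.
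\]
Up to bounded factors, $\mu_k$ equals $e^{2F_k}$, while $r_k$ and $v_k^2$ equal $e^{-2F_k}$.

Let $z\in(0,1]$. Join each $k\in\Lambda$ to $k+1$ by a resistance $r_k$, and to the ground by a conductance $z\mu_k$. The node $N$ is grounded. Inject a unit current at a node $j\in\Lambda$. Let $f_k$ be the resulting voltages and $I_k=(f_k-f_{k+1})/r_k$ the currents.

We have $f>0$ on $\Lambda$. By Kirchhoff's law the currents flow away from $j$, and their intensity decreases with the distance to $j$ on each side. In particular $f$ is maximal at $j$ and monotone on each side. Moreover
\begin{equation}\label{eq:total}
I_l+z\sum_{k\le l}\mu_kf_k=1\qquad (l\ge j).
\end{equation}

\begin{lemma}\label{lem:net}
Let $j<l$ and $\widetilde I_l=I_l-zs_l^2\mu_lf_l$. Then
\[
G_{jl}=\frac2\pi\,u_jv_l\int_0^{\pi/2}\widetilde I_l\big|_{z=\sin^2\gamma}\,d\gamma,
\qquad (1-\tau_l^2)(1-z)I_l\le\widetilde I_l\le I_l .
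\]
\end{lemma}

\begin{proof}
We have $r_k=c_k^2v_k^2-s_{k+1}^2v_{k+1}^2$ for $k\le N-2$, and $r_{N-1}=c_{N-1}^2v_{N-1}^2$. Hence $\sum_{i\ge k}r_i=c_k^2v_k^2+\sum_{i>k}v_i^2$. Since $c_ks_ku_kv_k=1$, it follows that
\[
(BB^T)_{kk'}=\delta_{kk'}+u_ku_{k'}\sum_{i\ge\max(k,k')}r_i .
\]
The last sum is the kernel of $\mathcal L^{-1}$, where $\mathcal L$ is the Laplacian of the chain of resistances grounded at $N$. Regarding $u$ and $\mu$ as diagonal matrices, we have $BB^T=1+u\mathcal L^{-1}u$. The substitution $w=\tan\gamma$, $z=\sin^2\gamma$ gives
\[
G=\frac2\pi\int_0^\infty(1+w^2BB^T)^{-1}B\,dw
=\frac2\pi\int_0^{\pi/2}u(\mathcal L+z\mu)^{-1}\mathcal L\,u^{-1}B\,d\gamma .
\]
The $j$-th row of $(\mathcal L+z\mu)^{-1}$ is $f$. The $l$-th column of $u^{-1}B$ is $v_l\chi$, where $\chi_k=1$ for $k<l$, $\chi_l=c_l^2$, and $\chi_k=0$ for $k>l$. Since $I_{l-1}=I_l+z\mu_lf_l$,
\[
\langle f,\mathcal L\chi\rangle=\sum_kI_k(\chi_k-\chi_{k+1})=c_l^2I_l-s_l^2I_{l-1}=\widetilde I_l .
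\]
This proves the formula.

For $k\ge j$ let $y_k=zt_k^2e^{2F_k}f_k/I_k>0$, so that $\widetilde I_l=(1-y_l)I_l$. It remains to show that
\[
y_k\le z(1-\tau_k^2)+\tau_k^2 .
\]
We use downward induction, starting from $y_{N-1}=z$. If the bound holds at $k+1$, then $y_{k+1}\le1$, and so
\[
I_k=I_{k+1}+z\mu_{k+1}f_{k+1}\ge z(t_{k+1}^2+c_{k+1}^{-2})e^{2F_{k+1}}f_{k+1}=ze^{2F_{k+1}}f_{k+1}.
\]
Therefore $f_k/I_k=r_k+f_{k+1}/I_k\le r_k+z^{-1}e^{-2F_{k+1}}$, which is the bound at $k$.
\end{proof}

\subsection{Upper and lower bounds on the entries}

\begin{lemma}\label{lem:up}
For $j<l$ we have $0\le G_{jl}\le\min\big(u_jv_l,\ C_0e^{-R(j,l)}\big)$, where $C_0$ is a constant.
\end{lemma}

\begin{proof}
Let $j\le i\le i'\le l$. Then $f_i\ge f_{i'}\ge r_{i'}I_{i'}\ge r_{i'}I_l$. By \eqref{eq:total}, $I_l\le(1+z\mu_ir_{i'})^{-1}$. Lemma~\ref{lem:net} now gives
\[
0\le G_{jl}\le\frac{u_jv_l}{\sqrt{1+\mu_ir_{i'}}}\le C_0\,e^{-(F_i-F_j)-(F_l-F_{i'})}.
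\]
We conclude by taking either $i'=l$ or $i=j$.
\end{proof}

\begin{lemma}\label{lem:low}
Let $-N\le a<j<l<b\le N-2$, $M=\sum_{k=a}^b\mu_k$ and $\rho=\sum_{k=a}^br_k$. Suppose that $M\rho\ge1$ and that, for some $\kappa\in(0,1]$,
\[
\sum_{a\le k<j}r_k\ge\kappa\rho,\qquad\sum_{l<k\le b}\mu_k\ge\kappa M .
\]
Then $G_{jl}\ge c\,\kappa^2u_jv_l/\sqrt{M\rho}$, where $c>0$ is a constant.
\end{lemma}

\begin{proof}
Let $z$ satisfy $\frac14\le zM\rho\le\frac12$. The currents between $a$ and $j$ have intensity at least $|I_a|$, so $\kappa\rho|I_a|\le f_j$. Since $|I_a|=z\sum_{k\le a}\mu_kf_k$, equation \eqref{eq:total} gives
\[
1\le I_l+zMf_j+|I_a|\le I_l+\frac{2f_j}{\kappa\rho}.
\]
For $j\le k\le b$ we have $I_k\le I_l+zMf_j$, and hence $f_b\ge\frac12f_j-\rho I_l$. The current $I_l$ feeds all the nodes in $(l,b]$, so $I_l\ge z\kappa Mf_b\ge\kappa f_b/4\rho$. These two inequalities give $f_j\le10\rho I_l/\kappa$. We deduce that $I_l\ge\kappa^2/21$.

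The values of $z$ considered are at most $\frac12$, and they correspond to an interval of $\gamma$ of length at least $1/(5\sqrt{M\rho})$. The claim follows from Lemma~\ref{lem:net}.
\end{proof}

\subsection{Proof of the criteria}

\begin{proof}[Proof of Proposition~\ref{prop:pos}]
By Lemma~\ref{lem:up}, $\|\Gamma\|_{\HS}$ is bounded uniformly in $N$. Moreover there is $l_0$, independent of $N$, such that the columns $l>l_0$ of $\Gamma$ form a matrix of norm at most $\frac14$.

Next, there is $\delta>0$ such that $G_{0l}\ge\delta$ for $0\le l\le l_0$ and all large $N$. For $l=0$ this is \eqref{eq:G00}. For $l\ge1$ it follows from Lemma~\ref{lem:low}, applied to a fixed long interval $[a,b]$. Indeed $M\rho\ge\sum_{k=a}^b\mu_kr_k\ge c(b-a)$.

The entries of $\Gamma$ are nonnegative, so its operator norm is attained at a unit vector $w\ge0$. We extend $w$ by zero to $\Lambda$. Suppose that $\|\Gamma\|\ge\frac12$. Since $\|\Gamma\|\le1$, the restriction of $w$ to $[0,l_0]$ has norm at least $\frac14$. As $G_{0l}\ge0$ for all $l\ge0$, we get $(Gw)_0\ge\delta/4$. Thus
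\[
1=\|Gw\|^2\ge\|\Gamma\|^2+\delta^2/16 .
\]
In all cases $1-\|\Gamma\|^2\ge\delta':=\min(3/4,\delta^2/16)$. We have $1-y\ge e^{-y/\delta'}$ for $0\le y\le1-\delta'$. So \eqref{eq:det} gives $m_N^2\ge\exp(-\|\Gamma\|_{\HS}^2/\delta')$, which is bounded away from zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:zero}]
Take $C_1$ and arbitrarily large $q$ with $\sup_j|F_{j+q}-F_j|\le C_1$. In this proof the constants may depend on $C_1$. Let $N>3q$ and $\Delta_k=[kq,(k+1)q)$ for $-3\le k\le2$. The sums of $\mu$ over these six intervals are comparable, and so are the sums of $r$.

For large $q$, Lemma~\ref{lem:low} therefore applies with $[a,b]=[-3q,3q-1]$, any $j\in\Delta_{-2}$, any $l\in\Delta_1$, and some $\kappa$ independent of $q$. Hence
\[
\sum_{j\in\Delta_{-2}}\sum_{l\in\Delta_1}G_{jl}^2
\ge\frac c{M\rho}\sum_{j\in\Delta_{-2}}u_j^2\sum_{l\in\Delta_1}v_l^2\ge c'>0 .
\]
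Along a sequence of such $q$ with $q_{i+1}\ge2q_i$, these blocks of $\Gamma$ are disjoint. So $\|\Gamma\|_{\HS}\to\infty$ as $N\to\infty$, and $m=0$ by \eqref{eq:det}.
\end{proof}

\section{Continuous transitions and arithmetical properties}

\begin{theorem}\label{thm:one}
Let $d=1$, and let $J_h,J_v$ have bounded variation. Then $m(\beta_c,x)=0$ for every irrational $\alpha$ and every $x$.
\end{theorem}

\begin{proof}
The function $\varphi_{\beta_c}$ has zero mean and bounded variation. Apply \eqref{eq:DK} and Proposition~\ref{prop:zero}.
\end{proof}

This covers, for instance, the Fibonacci model with any positive coupling values.

\begin{theorem}\label{thm:cont}
Let $d\ge1$, and suppose that $m(\beta_c,x)>0$ for at least one $x$.
\begin{enumerate}
\item If $J_h,J_v$ are real-analytic, then $\psi_\alpha(H)\le e^{-cH}$ for some $c>0$ and all large $H$.
\item If $J_h,J_v$ are of class $C^r$, then $r\le(d+1)\hat\omega(\alpha)$.
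\end{enumerate}
\end{theorem}

\begin{proof}
Write $\varphi=\varphi_{\beta_c}$, and suppose that $\sum_k|k||\hat\varphi(k)|<\infty$. By Dirichlet's theorem, for each $H$ there is $1\le q\le(2/\psi_\alpha(H))^d$ with $\max_i\|q\alpha_i\|\le\psi_\alpha(H)$. These integers $q$ tend to infinity with $H$. For $0<|k|\le H$,
\[
\Big|\sum_{n=0}^{q-1}e^{2\pi i nk\cdot\alpha}\Big|\le\frac{\pi\|qk\cdot\alpha\|}{2\|k\cdot\alpha\|}\le2d|k| .
\]
Therefore
\[
\sup_x|S_q\varphi(x)|\le2d\sum_k|k||\hat\varphi(k)|+2^d\,\psi_\alpha(H)^{-d}\sum_{|k|>H}|\hat\varphi(k)| .
\]
By Proposition~\ref{prop:zero}, the last term must tend to infinity with $H$.

In the analytic case the Fourier tail decays exponentially, and (1) follows.

For (2), suppose that $(d+1)\hat\omega<r'<r$. Then $\sum_k|k|^{2r'}|\hat\varphi(k)|^2<\infty$. Since $\hat\omega\ge d$, we have $r'>1+d/2$ and $r'>d\hat\omega+d/2$. By the Cauchy--Schwarz inequality, $\sum_k|k||\hat\varphi(k)|<\infty$ and the tail is $O(H^{d/2-r'})$. But $\psi_\alpha(H)=H^{-\hat\omega+o(1)}$ along a sequence of $H$. The last term tends to zero along that sequence, a contradiction.
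\end{proof}

\section{Models with $m(\beta_c)>0$}

\subsection{Analytic and smooth examples}

\begin{theorem}\label{thm:analytic}
Suppose that
\begin{equation}\label{eq:sing}
\psi_\alpha(H)\le\exp(-H\log^6H)\quad\text{for all large }H.
\end{equation}
\begin{enumerate}
\item For every $\varepsilon>0$ there is a real-analytic $J>0$ such that the model $J_h=J_v=J$ has a discontinuous transition, with $\int m(\beta_c,x)\,dx>1-\varepsilon$.
\item Let $J_h,J_v>0$ be real-analytic. There are real-analytic functions $J_v^{(n)}$, converging to $J_v$ uniformly on a complex neighbourhood of $\T^d$, such that each model $(J_h,J_v^{(n)})$ has the same $\beta_c$ as $(J_h,J_v)$ and a discontinuous transition. If $J_h$ and $J_v$ are constant, the $J_v^{(n)}$ are entire.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:smooth}
For every $\alpha$ and every $0<r<\hat\omega(\alpha)/6$, there is a model with $C^r$ couplings and a discontinuous transition. There is one with $C^\infty$ couplings if and only if $\hat\omega(\alpha)=\infty$.
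\end{theorem}

Both theorems come from a single construction. For $n\ge4$ let
\[
g_n(\theta)=1-\frac{\cos^{2n^5}(\pi\theta)}{\int_0^1\cos^{2n^5}(\pi y)\,dy}.
\]
This is a trigonometric polynomial of degree $n^5$ and zero mean, and its Fourier coefficients have modulus at most $1$. The integral in the denominator is at least $1/(2n^5+1)$. Hence $|g_n|\le2n^5$ and $\operatorname{Var}g_n\le5n^5$. The inequality $\cos y\le e^{-y^2/2}$ on $[0,\pi/2]$ gives
\begin{equation}\label{eq:g}
g_n(\theta)\ge1-(2n^5+1)e^{-\pi^2n/4}\ge\frac12\qquad\text{if }\|\theta\|\ge\frac1{2n^2}.
\end{equation}
Modulo $1$, the function $g_n$ is negative exactly on an interval $(-b_n,b_n)$, with $0<b_n<1/(2n^2)$.

Fix $n_0\ge4$ and $A\ge4$. We choose nonzero vectors $k_n\in\Z^d$ for $n\ge n_0$, and we write $P_n=1/\|k_n\cdot\alpha\|$. The first vector is chosen so that $P_{n_0}$ is large in terms of $n_0$ and $A$. Then $k_{n+1}$ is a nonzero vector of least norm such that
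\[
P_{n+1}\ge P_n^3 .
\]
We choose the signs so that $k_n\cdot\alpha\equiv1/P_n\pmod 1$. Finally we set
\begin{equation}\label{eq:phi}
\varphi(x)=\sum_{n\ge n_0}a_n\,g_n(k_n\cdot x),\qquad a_{n_0}=A,\quad a_{n+1}=P_n^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:reg}
The series \eqref{eq:phi} converges in $C^r$ for every $r<\hat\omega(\alpha)/6$. Under \eqref{eq:sing} it converges uniformly on every complex strip.
\end{lemma}

\begin{proof}
Put $H=|k_{n+1}|-1$. It tends to infinity with $n$, and $\psi_\alpha(H)>P_n^{-3}$ by minimality.

Let $6r<\omega<\hat\omega(\alpha)$. For large $n$ we get $H\le P_n^{3/\omega}$. The term of index $n+1$ then has $C^r$ norm $O(n^{5r+5}P_n^{3r/\omega-1/2})$, which is summable.

Under \eqref{eq:sing} we get $H\log^6H<3\log P_n$, so that $H=O\big(\log P_n/(\log\log P_n)^6\big)$. Since $\log P_n\ge3^{n-n_0}$, this gives $(n+1)^5|k_{n+1}|=o(\log P_n)$. On any fixed strip, the term of index $n+1$ is therefore bounded by $P_n^{-1/2+o(1)}$.
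\end{proof}

\subsection{The rises of the potential}

Let $F_0=0$ and $F_{j+1}-F_j=\varphi(x+j\alpha)$. Put
\[
D_n=\frac{P_n}{2n^2},\qquad
\mathcal G_n=\{x\in\T^d:\ \|k_\nu\cdot x\|\ge\nu^{-2}\text{ for all }\nu\ge n\}.
\]
The sequence $D_n$ is increasing, and $\mathcal G_n$ has measure at least $1-2/(n-1)$.

\begin{lemma}\label{lem:rise}
Let $n_1\ge n_0$ and $x\in\mathcal G_{n_1}$. If $j<0\le l$ and $l-j\ge D_{n_1}$, then $R(j,l)\ge(l-j)^{1/3}$.
\end{lemma}

\begin{proof}
Put $D=l-j$, and let $n\ge n_1$ satisfy $D_n\le D<D_{n+1}$. Write $F=\sum_\nu F^\nu$ according to \eqref{eq:phi}. Since $P_n\ge P_{n_0}^{3^{n-n_0}}$, all the numerical inequalities below hold once $P_{n_0}$ is large in terms of $n_0$ and $A$.

Let $\nu>n$. For $|i|\le D_\nu$ we have $\|k_\nu\cdot(x+i\alpha)\|\ge1/(2\nu^2)$. By \eqref{eq:g}, each increment of $F^\nu$ on $[j,l]$ is at least $a_\nu/2$.

Let $\nu<n$. Since $\nu^5\le P_\nu/2$, the Birkhoff sums of each harmonic of $g_\nu(k_\nu\cdot x)$ are bounded by $P_\nu/2$. So $F^\nu$ has oscillation at most $A\nu^5P_\nu$. The total oscillation of these lower levels is at most
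\[
An^6P_n^{1/3}\le P_n^{2/5}-7An^5 .
\]
It remains to deal with the level $n$. There are two cases.

\emph{Case 1: $D\ge P_n$.} Let $q=\lfloor P_n\lfloor D/P_n\rfloor\rfloor$. Then $D/3\le q\le D$ and $\|q/P_n\|\le1/P_n$. The Birkhoff sum of length $q$ of each harmonic of $g_n(k_n\cdot x)$ is thus at most $\pi/2$ in modulus. Hence $|F^n_{j+q}-F^n_j|\le\pi An^5$. Counting the contribution of the level $n+1$, we obtain
\[
R(j,l)\ge F_{j+q}-F_j\ge\tfrac16DP_n^{-1/2}-P_n^{2/5}\ge\tfrac16D^{1/2}-D^{2/5}\ge D^{1/3}.
\]

\emph{Case 2: $D<P_n$.} Let $\theta_0\in[n^{-2},1-n^{-2}]$ represent $k_n\cdot x$. Put $s=\theta_0+j/P_n$, $t=\theta_0+l/P_n$ and $b=b_n$. Then $\theta_0\in[s,t]$ and $1/(2n^2)\le t-s<1$. We claim that some $\theta\in[s,t]$ satisfies
\begin{equation}\label{eq:claim}
\max\Big(\int_s^\theta g_n,\ \int_\theta^tg_n\Big)\ge\frac1{4n^2}.
\end{equation}
The points of $[s,t]$ within $1/(2n^2)$ of $\theta_0$ form an interval of length at least $1/(2n^2)$, on which $g_n\ge\frac12$. Also $g_n\ge0$ on $[b,1-b]$. So if $s\ge b$ we can take $\theta=\min(t,1-b)$, and if $t\le1-b$ we can take $\theta=\max(s,b)$.

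Otherwise $-b<t-1<s<b$, and therefore $\int_s^tg_n=-\int_{t-1}^sg_n\ge0$. It follows that
\[
\int_s^{1-b}g_n+\int_b^tg_n=\int_s^tg_n+\int_b^{1-b}g_n\ge\frac{1-n^{-2}}2 .
\]
Thus \eqref{eq:claim} holds with $\theta=1-b$ or with $\theta=b$.

Choose an integer $i\in[j,l]$ with $|\theta_0+i/P_n-\theta|\le1/P_n$. We compare the integrals in \eqref{eq:claim} with their Riemann sums. Since $\operatorname{Var}g_n+\sup|g_n|\le7n^5$,
\[
\max(F^n_i-F^n_j,\ F^n_l-F^n_i)\ge\frac{a_nP_n}{4n^2}-7An^5 .
\]
We have $a_n\ge P_n^{-1/6}$, and the higher levels contribute positively. Hence
\[
R(j,l)\ge\frac{P_n^{5/6}}{4n^2}-P_n^{2/5}\ge P_n^{1/3}\ge D^{1/3}.\qedhere
\]
\end{proof}

\subsection{Proof of the theorems}

The map $\Psi(K)=2K+\log\tanh K$ is an analytic diffeomorphism from $(0,\infty)$ onto $\R$. Put
\[
J_h=J_v=J=\Psi^{-1}\circ\varphi .
\]
Then $\varphi_1=\varphi$ has zero mean, so $\beta_c=1$. Almost every $x$ belongs to some $\mathcal G_{n_1}$, and there are $D$ pairs $j<0\le l$ with $l-j=D$. By Lemma~\ref{lem:rise} and Proposition~\ref{prop:pos}, this model has a discontinuous transition.

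\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
By Lemma~\ref{lem:reg}, the function $J$ is $C^r$ for every $r<\hat\omega(\alpha)/6$. In particular it is $C^\infty$ when $\hat\omega(\alpha)=\infty$. The converse is Theorem~\ref{thm:cont}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:analytic}]
(1) By Lemma~\ref{lem:reg}, $J$ is real-analytic. It remains to estimate the jump. Let $x\in\mathcal G_{n_0}$. For $|i|\le D_{n_0}$, \eqref{eq:g} gives $\varphi(x+i\alpha)\ge A/2$, and hence $K_i\ge A/4\ge1$. So $u_jv_l\le e^{-A(l-j)/2}$ whenever $j<0\le l$ and $l-j<D_{n_0}$. Combining \eqref{eq:det} with Lemmas~\ref{lem:up} and~\ref{lem:rise},
\[
1-m(\beta_c,x)^2\le\sum_{D\ge1}De^{-AD}+C_0^2\sum_{D\ge D_{n_0}}De^{-2D^{1/3}} .
\]
For large $P_{n_0}$ we have $|\varphi|\le2An_0^5+1$, so $C_0$ depends only on $n_0$ and $A$.

We now choose $n_0$ so that $\mathcal G_{n_0}$ has measure close to $1$. We then choose $A$ so that the first sum is small, and finally $P_{n_0}$ so that the second term is small.

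(2) Let $\beta_c$ and $\varphi_{\beta_c}$ be those of the given model. Let $U_n$ be the tail of \eqref{eq:phi} after the index $n$, and let $V_n$ be the part of the Fourier series of $\varphi_{\beta_c}$ with $|k|>n$. Put
\[
J_v^{(n)}=J_v+\frac{U_n-V_n}{2\beta_c}.
\]
These functions converge to $J_v$ on a complex strip, and they are positive on $\T^d$ for large $n$. If $J_h$ and $J_v$ are constant, then $V_n=0$ and $J_v^{(n)}$ is entire.

At $\beta_c$, the potential of the new model is generated by $\varphi_{\beta_c}-V_n+U_n$. This function has zero mean, so the critical point is unchanged. It differs from $\varphi$ by a trigonometric polynomial of zero mean, whose Birkhoff sums are bounded. The rises therefore differ by a bounded amount from those in Lemma~\ref{lem:rise}, and Proposition~\ref{prop:pos} applies for almost every $x$.
\end{proof}

\subsection{Construction of frequencies with intertwined denominators}

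Vectors satisfying \eqref{eq:sing} go back to Khintchine \cite{Kh}. We recall a construction of the type used in \cite{Yo}.

\begin{proposition}
For every $d\ge2$ there is $\alpha\in\T^d$, with $1,\alpha_1,\dots,\alpha_d$ rationally independent, such that $\psi_\alpha(H)\le e^{-H^2}$ for all large $H$.
\end{proposition}

\begin{proof}
Choose the partial quotients of $\alpha_1$ and $\alpha_2$ alternately, so that the denominators $q_n$ and $q'_n$ of their convergents satisfy
\[
q'_n\ge\exp(q_n^2),\qquad q_{n+1}\ge\exp(q_n'^{\,2}).
\]
For $q_n\le H\le q'_n$ we have $\psi_\alpha(H)\le\|q_n\alpha_1\|\le1/q_{n+1}\le e^{-H^2}$. For $q'_n\le H\le q_{n+1}$ we use $\|q'_n\alpha_2\|$ in the same way.

Suppose that $k_1\alpha_1+k_2\alpha_2\in\Z$ with $k_2\ne0$. For large $n$ we have $|k_2|q_n<q'_n$, and so
\[
\frac1{2q'_n}\le\|k_2q_n\alpha_2\|=\|k_1q_n\alpha_1\|\le\frac{|k_1|}{q_{n+1}},
\]
which is impossible. Hence $1,\alpha_1,\alpha_2$ are independent. Adding further independent coordinates can only decrease $\psi_\alpha$.
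\end{proof}

\begin{remark}
We do not know the exact arithmetical condition in the analytic class, which lies between Theorem~\ref{thm:cont}(1) and \eqref{eq:sing}. In finite smoothness we have only shown that the critical regularity lies between $\hat\omega(\alpha)/6$ and $(d+1)\hat\omega(\alpha)$.
\end{remark}

\section{Appendix}

\subsection{The transfer matrix}

\begin{proof}[Proof of Lemma~\ref{lem:det}]
We describe a row of the strip by the signs $\sigma_{j,y}\sigma_{j+1,y}$, $j\in\Lambda$, whose product is $1$. On $(\R^2)^{\otimes\Lambda}$, let $Z_j$ multiply by the $j$-th sign and let $X_j$ flip it. Up to a constant, the transfer matrix is the restriction to the subspace $\prod_jZ_j=1$ of
\[
T=e^{\frac12\sum K_jZ_j}\ e^{\sum_{j\le N-2}L_j^*X_jX_{j+1}}\ e^{\frac12\sum K_jZ_j},\qquad\tanh L_j^*=\tau_j .
\]
On this subspace $T$ has positive entries. The law of a row is the square of its unit Perron--Frobenius vector.

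Put $\xi_j=X_j\prod_{i<j}Z_i$ and $\zeta_j=\xi_jZ_j$. These matrices anticommute pairwise. The $\xi_j$ are symmetric with square $1$, and the $\zeta_j$ are antisymmetric with square $-1$. Moreover $Z_j=\xi_j\zeta_j$ and $X_jX_{j+1}=\zeta_j\xi_{j+1}$. It follows that $W\mapsto T^{-1}WT$ acts on their span by the positive definite matrix $Q=e^{h_1}e^{2h_2}e^{h_1}$, where
\[
h_1\xi_j=K_j\zeta_j,\quad h_1\zeta_j=K_j\xi_j,\qquad
h_2\xi_{j+1}=-L_j^*\zeta_j,\quad h_2\zeta_j=-L_j^*\xi_{j+1},
\]
and $h_2\xi_{-N}=h_2\zeta_{N-1}=0$.

Let $\Theta_i=\tanh h_i$, $\Theta=\Theta_1+\Theta_2$ and $\mathbf c=\cosh h_1$. We have $e^{\pm h_1}=(1\pm\Theta_1)\mathbf c$ and $e^{2h_2}=(1-\Theta_2)^{-1}(1+\Theta_2)$. Hence
\[
Q-1=2e^{h_1}(1-\Theta_2)^{-1}\Theta\,\mathbf c,\qquad
Q+1=2e^{h_1}(1-\Theta_2)^{-1}(1+\Theta_2\Theta_1)\,\mathbf c .
\]
The $(\zeta,\xi)$ block of $\Theta$ is bidiagonal, with $t_j$ on the diagonal and $-\tau_j$ above it. Its inverse is upper triangular, with entries $e^{F_j-F_l}/t_l$ for $j\le l$. Since $1+\Theta_2\Theta_1=\mathbf c^{-2}+\Theta\Theta_1$, we obtain, in the basis $(\xi,\zeta)$,
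\[
(Q-1)^{-1}(Q+1)=\mathbf c^{-1}\Theta^{-1}\mathbf c^{-1}+\Theta_1=\begin{pmatrix}0&B\\B^T&0\end{pmatrix}.
\]
The eigenvectors of $Q$ with eigenvalue less than $1$ span the negative spectral subspace of this matrix. By the singular value decomposition of $B$, that subspace is spanned by the operators $\xi_j-\sum_lG_{jl}\zeta_l$, $j\in\Lambda$.

Let $\Omega$ be a real unit eigenvector for the largest eigenvalue of $T$ on the whole space. If $T^{-1}WT=\lambda W$ with $0<\lambda<1$, then $W\Omega=0$, since otherwise $W\Omega$ would be an eigenvector with a larger eigenvalue. Therefore
\[
\Big(\xi_j-\sum_lG_{jl}\zeta_l\Big)\Omega=0\qquad (j\in\Lambda).
\]
These operators and their adjoints span the same space as the $\xi_j$ and $\zeta_j$. So $\Omega$ is a Fock vacuum and Wick's theorem applies.

For $j\ne l$, the matrices $\xi_j\xi_l$ and $\zeta_j\zeta_l$ are antisymmetric, so their expectations in $\Omega$ vanish. Since $\zeta_l\Omega=\sum_jG_{jl}\xi_j\Omega$, we get $\langle\Omega,\xi_j\zeta_l\Omega\rangle=G_{jl}$. Wick's theorem gives
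\[
\Big\langle\Omega,\prod_{j\in S}Z_j\,\Omega\Big\rangle=\det(G_{jl})_{j,l\in S}.
\]
For $S=\Lambda$ the right-hand side is $1$, because $\det B>0$. So $\Omega$ lies in the subspace $\prod_jZ_j=1$, and up to sign it is the Perron--Frobenius vector there. This proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACCN} M. Aizenman, J. T. Chayes, L. Chayes, C. M. Newman, \emph{Discontinuity of the magnetization in one-dimensional $1/|x-y|^2$ Ising and Potts models}, J. Stat. Phys. 50 (1988).

\bibitem{ADS} M. Aizenman, H. Duminil-Copin, V. Sidoravicius, \emph{Random currents and continuity of Ising model's spontaneous magnetization}, Comm. Math. Phys. 334 (2015).

\bibitem{Ca} J. W. S. Cassels, \emph{An introduction to Diophantine approximation}, Cambridge Univ. Press, 1957.

\bibitem{CHM} D. Chelkak, C. Hongler, R. Mahfouf, \emph{Magnetization in the zig-zag layered Ising model and orthogonal polynomials}, arXiv:1904.09168.

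\bibitem{CCL} P. J. D. Crowley, A. Chandran, C. R. Laumann, \emph{Quasiperiodic quantum Ising transitions in 1D}, Phys. Rev. Lett. 120 (2018), 175702.

\bibitem{DGT} H. Duminil-Copin, C. Garban, V. Tassion, \emph{Long-range order for critical Book-Ising and Book-percolation}, arXiv:2011.04644.

\bibitem{DL} H. Duminil-Copin, M. Lis, \emph{On the double random current nesting field}, arXiv:1712.02305.

\bibitem{Fa} B. Fayad, \emph{Analytic mixing reparametrizations of irrational flows}, Ergodic Theory Dynam. Systems 22 (2002).

\bibitem{Fi} D. S. Fisher, \emph{Critical behavior of random transverse-field Ising spin chains}, Phys. Rev. B 51 (1995).

\bibitem{FV} S. Friedli, Y. Velenik, \emph{Statistical mechanics of lattice systems}, Cambridge Univ. Press, 2017.

\bibitem{GM} M. Gallone, V. Mastropietro, \emph{Universality in the 2d quasi-periodic Ising model and Harris--Luck irrelevance}, arXiv:2304.01736.

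\bibitem{He} M. Herman, \emph{Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations}, Publ. Math. IH\'ES 49 (1979).

\bibitem{IT} F. Igl\'oi, L. Turban, \emph{Relevant aperiodic modulation in the 2d Ising model}, arXiv:cond-mat/9406035.

\bibitem{Kh} A. Khintchine, \emph{\"Uber eine Klasse linearer diophantischer Approximationen}, Rend. Circ. Mat. Palermo 50 (1926).

\bibitem{Lu} J.-M. Luck, \emph{Critical behavior of the aperiodic quantum Ising chain in a transverse magnetic field}, J. Stat. Phys. 72 (1993).

\bibitem{MW} B. M. McCoy, T. T. Wu, \emph{Theory of a two-dimensional Ising model with random impurities. I. Thermodynamics}, Phys. Rev. 176 (1968).

\bibitem{SML} T. D. Schultz, D. C. Mattis, E. H. Lieb, \emph{Two-dimensional Ising model as a soluble problem of many fermions}, Rev. Mod. Phys. 36 (1964).

\bibitem{Ya} C. N. Yang, \emph{The spontaneous magnetization of a two-dimensional Ising model}, Phys. Rev. 85 (1952).

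\bibitem{Yo} J.-C. Yoccoz, \emph{Centralisateurs et conjugaison diff\'erentiable des diff\'eomorphismes du cercle}, Ast\'erisque 231 (1995).

\end{thebibliography}

\end{document}
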